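\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{TermConj}{Termination of Flips Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{p}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}
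\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dif}{dif}
\DeclareMathOperator{\Fr}{Fr}
\numberwithin{equation}{section}

\begin{document}

\title[Termination of Flips in Dimension Six]{On the Termination of Flips for Log Canonical Generalized Pairs of Dimension Six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that flips terminate for pseudo-effective NQC log canonical generalized pairs of dimension $6$. Pseudo-effectivity is not needed if the base has positive dimension, or if the dimension is at most $5$. The main ingredients are a construction of valuations with small log discrepancy on klt varieties of large Cartier index, and a difficulty which intersection cohomology bounds from below.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The ground field is $\C$ unless we say otherwise. Terminology is fixed in Section \ref{sec:prelim}.

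Generalized pairs, or g-pairs, go back to Birkar and Zhang \cite{BZ16}. Inductive approaches to the Minimal Model Program (MMP) lead to them even when one starts from a usual pair. We study the following problem.

\begin{TermConj}
No NQC lc g-pair $(X/Z,B+M)$ admits an infinite sequence of flips over $Z$.
\end{TermConj}

For usual pairs, dimension $3$ was completed in \cite{Kaw92,Sho96}, and many cases in dimension $4$ were settled in \cite{KMM87,AHK07}. Birkar \cite{Bir07} reduced the effective case to termination in lower dimensions, and Hacon and Moraga \cite{HM20} extended his method to weak Zariski decompositions. Chen and Tsakanikas \cite{CT}, and independently Moraga \cite{Mor18}, proved the conjecture for pseudo-effective g-pairs of dimension $4$.

More recently, the preprints \cite{OAIa,OAIb} removed pseudo-effectivity in dimension $4$ for rational coefficients, and \cite{OAIc} established the existence of minimal models for projective lc $\Q$-pairs. Through Birkar's reduction, termination for fourfolds leads as far as the pseudo-effective case in dimension $5$. Beyond this, termination is known for projective klt pairs with big boundary or of log general type, in dimension $5$ by \cite{HLZ} and in general by \cite{Has26}. It is also known for $K$-flips starting from a projective $\Q$-factorial Gorenstein terminal variety of dimension at most $6$ \cite{Ji26}.

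Our main result raises the dimension in \cite[Theorem 1.1]{CT} from $4$ to $6$. Singularities, coefficients and base are as general as there. Structure morphisms $X\to Z$ are always surjective.

\begin{thm}\label{thm:six}
Let $(X/Z,B+M)$ be an NQC lc g-pair of dimension $6$. Assume that $K_X+B+M$ is pseudo-effective over $Z$, or that $\dim Z>0$. Then every sequence of $(K_X+B+M)$-flips over $Z$ is finite.
\end{thm}

We use \cite{OAIc} only when $Z$ is a point, and only to produce an NQC weak Zariski decomposition. Theorem \ref{thm:six} rests on the next two statements, which do not depend on \cite{OAIa,OAIb,OAIc}.

\begin{thm}\label{thm:five}
The Termination of Flips Conjecture holds in dimension at most $5$.
\end{thm}

\begin{thm}\label{thm:base}
Suppose that flips terminate for $\Q$-factorial NQC klt g-pairs of dimension less than $n$. Then they terminate for every NQC lc g-pair $(X/Z,B+M)$ of dimension $n$ with $\dim Z>0$.
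\end{thm}

To prove Theorem \ref{thm:five} we bound Cartier indices along a sequence of flips. For threefolds this is done with Kawamata's theorem that a terminal point of index $r$ has a divisor of discrepancy $1/r$. The following substitute holds in every dimension. By a \emph{valuation} we mean a positive integral multiple of $\ord_E$, where $E$ is a prime divisor over $X$.

\begin{thm}\label{thm:rec}
Let $X$ be a $\Q$-factorial klt variety of dimension $n$, let $D_1,\dots,D_s$ be Weil divisors on $X$, and let $v$ be a valuation such that some $v(D_l)$ is not an integer. Then there are valuations $v_+$ and $v_-$ with
\[
v_\pm(D_l)\equiv\pm v(D_l) \pmod{\Z}\ \text{ for all } l,\qquad a(v_+,X)+a(v_-,X)\le n .
\]
\end{thm}

For quotient singularities this is the inequality $\operatorname{age}(g)+\operatorname{age}(g^{-1})\le n$, so the bound is sharp. The proof degenerates annuli in the smooth locus of $X$ to a node. It combines Drinfeld's finite-dimensional model of arc spaces \cite{Dri02} with Mori's use of Frobenius \cite{Mori79}. Orbifold curves were used to bound log discrepancies of isolated Fano cones in \cite{LZ}. Hacon and Wang \cite{HW26} use valuations to bound Cartier indices along an MMP with scaling.

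If $n\le5$, then Theorem \ref{thm:rec} turns a large Cartier index into many divisors of log discrepancy less than $2+\varepsilon$. We count these with a difficulty in the tradition of \cite{Sho85,AHK07}; for this count we claim no priority over the fourfold arguments of \cite{OAIa,OAIb}. Once indices are bounded, we finish with Shokurov's argument \cite{Sho04}, cf.\ \cite{CGN}. That argument needs the lower semicontinuity of minimal log discrepancies, which for usual pairs is the main theorem of \cite{Lan26}. Our method gives a short proof of the form we need, and we include it.

We do not settle the conjecture for projective sixfolds over a point that are not pseudo-effective. Remark \ref{rem:limit} shows where our index bound stops.

\medskip

\textit{Structure of the paper}: Section \ref{sec:prelim} collects notation and quoted results. Theorem \ref{thm:rec} is proved in Section \ref{sec:arcs}. Section \ref{sec:five} treats projective klt g-pairs of dimension at most $5$. Theorems \ref{thm:six}, \ref{thm:five} and \ref{thm:base} are proved in Section \ref{sec:main}.

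\section{Preliminaries}\label{sec:prelim}

\subsection{Generalized pairs and flips}

We follow \cite{KM98} and \cite[Section 2]{CT}. Thus $X\to Z$ is a projective morphism of normal quasi-projective varieties. The nef part $M$ of an NQC g-pair is the pushforward of a divisor $\sum\mu_jM_j'$ on a higher model, where $\mu_j>0$ and each $M_j'$ is Cartier and nef over $Z$. We write $M$ also for its trace on other models. Log discrepancies are denoted by $a(E,X,B+M)$, or by $a(E,X)$ if boundary and nef part vanish, and are extended linearly to valuations. The \emph{trivial valuation} has center $X$ and log discrepancy $0$.

For a sequence of flips $X_0\dto X_1\dto\cdots$ we put $a_i:=a(\,\cdot\,,X_i,B_i+M)$, and we denote the flipping and flipped loci by $L_i\subset X_i$ and $L_i^+\subset X_{i+1}$. Then $a_i(E)\le a_{i+1}(E)$. The inequality is strict exactly when $E$ is centered in $L_i$, or equivalently in $L_i^+$.

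We write $(\mathrm T_n)$ for the termination of flips for $\Q$-factorial NQC klt g-pairs of dimension at most $n$, over any base. It implies the existence of minimal models for smooth varieties of these dimensions.

\begin{thm}\label{thm:quoted}
Let $(X/Z,B+M)$ be an NQC lc g-pair of dimension $n$, and assume $(\mathrm T_{n-1})$.
\begin{enumerate}[\upshape(i)]
\item \cite[Lemma 2.19]{CT} A sequence of flips $X_i\to Z_i\leftarrow X_{i+1}$ lifts to maps $Y_i\dto Y_{i+1}$ between $\Q$-factorial dlt blow-ups, each of which is an MMP over $Z_i$.
\item \cite[Section 5]{LMT} If the g-pair is $\Q$-factorial dlt, then in any sequence of flips only finitely many flipping loci meet $\lfloor B_i\rfloor$.
\item \cite[Theorem 1.3]{CT} If $K_X+B+M$ has an NQC weak Zariski decomposition over $Z$, then its flips over $Z$ terminate.
\item \cite[Theorem E]{LT19}, \cite[Proposition 5.1]{HanLi} Such a decomposition exists if $K_X+B+M$ is pseudo-effective over $Z$ and all smooth $n$-folds with relatively pseudo-effective canonical class have relative minimal models.
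\end{enumerate}
\end{thm}

\begin{rem}\label{rem:lctoklt}
Assume $(\mathrm T_{n-1})$. An infinite sequence of NQC lc flips in dimension $n$ gives an infinite sequence of $\Q$-factorial NQC klt flips over the same base. Indeed, lift it by (i), discard finitely many steps, and remove the reduced boundary by (ii).
\end{rem}

\begin{thm}\label{thm:uniform}
Consider the NQC lc g-pairs of dimension $n$ for which the coefficients of $B$ and the $\mu_j$ lie in a fixed finite set.
\begin{enumerate}[\upshape(i)]
\item \cite[Theorem 1.5]{BZ16} The lc thresholds of effective $\Q$-Cartier Weil divisors with respect to these g-pairs satisfy the ascending chain condition.
\item \cite[Theorem 1.4]{Chen20} Each such g-pair is a convex combination of lc g-pairs on the same variety, with the same $M_j'$, such that the weights lie in a fixed finite set of positive real numbers and all coefficients lie in a fixed finite set of rational numbers.
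\end{enumerate}
\end{thm}

\subsection{Contact vectors}

Let $Y\to X$ be a log resolution on which the nef part descends. Let $\sum E_j$ be an snc divisor containing the exceptional locus and the strict transform of $B$. A \emph{contact vector} is a vector $\mm=(m_j)$ of non-negative integers with $\bigcap_{m_j>0}E_j\neq\emptyset$. Together with a component of this intersection, it defines a monomial valuation $v_\mm$, which is trivial if $\mm=0$. Its log discrepancy is $\sum m_j\,a(E_j,X,B+M)$.

If $E$ is a prime divisor over $X$ and $m_j=\ord_E(E_j)$, then
\begin{equation}\label{eq:split}
a(E,X,B+M)=a(v_\mm,X,B+M)+\ell,\qquad \ell:=a\big(E,Y,\textstyle\sum E_j\big)\in\Z_{\ge0}.
\end{equation}
Here $\ell$ is at least the codimension of the center of $E$ in the smallest stratum containing it, and $\ell=0$ exactly when $E$ is monomial. In particular, the log discrepancies of one klt g-pair take only finitely many values below any given bound.

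\section{Arcs on Klt Varieties}\label{sec:arcs}

In this section we prove Theorem \ref{thm:rec}. A dimension count first bounds the log discrepancies that appear when curves in the smooth locus degenerate (Proposition \ref{prop:key}). Applying it in positive characteristic, we show that some multiple of an arc can be moved into the smooth locus (Proposition \ref{prop:smoothing}). This supplies the degenerations that we need.

\subsection{A finite-dimensional model}\label{ss:model}

Let $X$ be an affine klt variety of dimension $n$ over an algebraically closed field $\Bbbk$ of characteristic zero. Fix Weil divisors $D_1,\dots,D_s$, and assume that they and $K_X$ have principal multiples.

Choose a finite morphism $\pi=\bx\colon X\to\A^n$. It is flat, since $X$ is Cohen--Macaulay. Let $y\in\cO(X)$ generate the function field over $\Bbbk(\bx)$, with monic minimal polynomial $F_0(\bx,y)$. Let $g(\bx)\neq0$ be a multiple of its discriminant which vanishes on every $D_l$, and put
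\[
F:=gF_0,\qquad h:=\partial F/\partial y,\qquad U:=\{h\ne0\}=\{g\neq0\}\subset X .
\]
Then $\cO(U)=\Bbbk[\bx,y,h^{-1}]/(F)$. Let $\mu\colon Y\to X$ be a projective resolution which is an isomorphism over $U$, such that $Y\setminus U=\bigcup E_j$ is snc. By enlarging $g$ we can make $Y$ dominate any given model. Let $X^\circ\subset X$ be the largest open set over which $\mu$ is an isomorphism. It is smooth, and its complement has codimension at least $2$. Let $R$ be the ramification divisor of $\pi$; it too has a principal multiple.

An \emph{arc} is a morphism $\gamma\colon\Spec\Omega[[t]]\to X$, where $\Omega\supset\Bbbk$ is algebraically closed, which sends the generic point to $U$. It lifts to $Y$ and has a contact vector $\mm=(\ord_\gamma E_j)$. We put $a(\gamma):=a(v_\mm,X)$ and $|\mm|:=\sum m_j$. The Jacobian of $Y\to\A^n$ vanishes along $\gamma$ to order
\begin{equation}\label{eq:jac}
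e(\gamma)=\ord_\gamma R+a(\gamma)-|\mm| .
\end{equation}
Fix an integer $C\ge1$ such that $e(\gamma)\le C\ord_\gamma h$ for all $\gamma$.

We use Hensel's lemma in the following form, as in \cite[Lemma 3.4]{DL99}. Let $e=e(\gamma)$ and $l>2e$. Every arc in $\A^n$ congruent to $\bx(\gamma)$ modulo $t^l$ has a unique lift to $Y$ congruent to $\gamma$ modulo $t^{l-e}$. The jets on $Y$ modulo $t^l$ which are congruent to $\gamma$ modulo $t^{l-e}$ and have the same image as $\gamma$ form an affine space of dimension $e$. As $\pi$ is finite, the set of all jets with this image and with Jacobian order $e$ is a finite union of such spaces.

Now let $(T,0)$ be a smooth pointed affine curve. Let $\cC\to T$ be a flat family of reduced affine curves which is smooth over $T\setminus0$, and let $\delta$ be the total $\delta$-invariant of $\cC_0$. Let $\sH=\{\eta=0\}\subset\cC$ be a principal divisor which is finite and flat over $T$ and contains the singular points of $\cC_0$.

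For $N\ge3$, let $\cM_d$ be the scheme of finite type parametrizing quadruples $(\tau,\sD,\bx,y)$, where
\begin{itemize}
\item $\tau\in T$, and $\sD\supset\sH_\tau$ is an effective Cartier divisor of degree $d$ on $\cC_\tau$, with ideal $I$;
\item $\bx\in(\cO_{\cC_\tau}/I^N)^n$ and $y\in\cO_{\cC_\tau}/I^{N-1}$;
\item $\eta h(\bx,y)$ generates $I/I^2$, and $\eta F(\bx,y)\in I^N$.
\end{itemize}
The last condition does not depend on the lift of $y$. Given any lift of $\bx$ to the $I$-adic completion, Newton's method lifts $y$ so that $F(\bx,y)=0$. We call the result a \emph{solution}.

For a geometric point of $\cM_d$, a solution gives an arc $\gamma_\xi$ at each point $\xi$ over $\sD$ on the normalization of $\cC_\tau$. For a $\Bbbk[[s]]$-point with $\tau\ne0$ generically, the surface $\cC\times_T\Spec\Bbbk[[s]]$ is normal. A solution then gives a morphism from its completion along $\sD$ to $X$.

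\begin{lem}\label{lem:constant}
The following hold for all $d$ if $N$ is large.
\begin{enumerate}[\upshape(i)]
\item The origins and contact vectors of the arcs $\gamma_\xi$ do not depend on the solution.
\item For $D\in\{R,D_1,\dots,D_s\}$, the function $\deg_D:=\sum_\xi\ord_{\gamma_\xi}D$ is locally constant on $\cM_d$. On the fiber $\tau=0$, so is the partial sum $\deg_{D,\Gamma}$ over each irreducible component $\Gamma$ of $\cC_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $(\bx,y)$ and $(\bx',y')$ be solutions, and let $\nu$ be the multiplicity of $\sD$ at $\xi$. Hensel's lemma gives an arc over $\bx'$ which is congruent to $\gamma_\xi$ modulo $t^{(N-C)\nu}$. Its $y$-coordinate and $y'$ are roots of $F_0(\bx',\cdot)$ which are congruent modulo $t^{\nu+1}$. They coincide, because $\partial F_0/\partial y$ has order at most $\nu$.

(ii) Write $rD=\operatorname{div}\rho$, where $\rho$ is a unit on $U$. For some $m$, both $P_\pm:=\rho^{\pm1}h^m$ are polynomials in $\bx$ and $y$. On a solution they generate ideals containing $I^{2m}$. So if $N>2m$, then $\sum_\xi\ord_{\gamma_\xi}P_\pm$ is the length of $\cO_{\cC_\tau}/(P_\pm,I^{N-1})$. These two lengths are upper semicontinuous, and their sum is the constant $2m(d-\deg\sH_\tau)$. Hence both are locally constant. Over $\tau=0$, apply the same argument to the corresponding lengths on all the components $\Gamma$.
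\end{proof}

From now on $N$ is fixed and large.

\begin{dfn}
A point of $\cM_d$ with $\tau\neq0$ is \emph{good} if all its arcs start in $X^\circ$. If $\sH\to T$ has a section $\sP$, we may vary this notion in one or both of the following ways.
\begin{enumerate}[(a)]
\item We fix $E\in\{E_j\}$. The arc at $\sP(\tau)$ is required to have contact $1$ with $E$ and $0$ with the other $E_j$, instead of starting in $X^\circ$.
\item We fix a closed set $\Sigma\subset T\times X$ which, over $T\setminus0$, is locally defined by $c_0$ equations. The arc at $\sP(\tau)$ is required to start in $\Sigma_\tau$.
\end{enumerate}
The \emph{cost} is $c:=a(E,X)+c_0$, where a term is omitted if its requirement is not imposed. We write $\overline\cG_d\subset\cM_d$ for the closure of the set of good points.
\end{dfn}

\begin{lem}\label{lem:dim}
\begin{enumerate}[\upshape(i)]
\item The good points form a constructible set, and each irreducible component of $\overline\cG_d$ has dimension at least $1+ndN-\deg_R-c$.
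\item The points of $\cM_d$ with $\tau=0$, with $\sD$ supported on $\sH_0$, and with prescribed contact vectors form a constructible set of dimension at most
\[
ndN+n\delta-\deg_R-\textstyle\sum_\xi a(\gamma_\xi).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose that (a) is imposed. Consider the triples $(\tau,\sD',f)$ such that $\tau\neq0$, the divisor $\sD'$ is effective, $\sD=\sH_\tau+(\ord_Eh)\,\sP(\tau)+\sD'$ has degree $d$, and $f\colon N\sD\to Y$ is a morphism. They form a smooth scheme of dimension $1+\deg\sD'+ndN$.

The condition $f(\sP(\tau))\in E$ is one equation. Given it, the vanishing of $h\circ f$ on $\sD-\sH_\tau$ amounts to $\deg\sD'$ equations. Requirement (b) adds $c_0$ equations. The remaining conditions for $f$ to define a good point are open. We obtain a scheme $\cG_d$ which maps onto the set of good points, and whose components have dimension at least $ndN-c_0$. By Hensel's lemma and \eqref{eq:jac}, the fibers of $\cG_d\to\cM_d$ have dimension at most $\deg_R+a(E,X)-1$. This gives the bound. Without (a) there is one equation less, and the fibers have dimension at most $\deg_R$.

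(ii) The pullback $\tilde I$ of $I$ to the normalization of $\cC_0$ is determined by the contact vectors. Choose $L\gg0$ such that $\tilde I^{L-C-N}$ lies in the conductor. Then $\tilde I^{L-C}\subset I^N$.

The jets on $Y$ modulo $\tilde I^L$ with the prescribed contact vectors $\mm_\xi$ form a variety of dimension $ndL-\sum|\mm_\xi|$. Those for which $\bx$ and $y$ descend to $\cC_0$ form a closed subset, which maps onto the set in question. Over a given point of that set, the lifts of $\bx$ modulo $\tilde I^L$ form an affine space of dimension
\[
n\dim (I^N/\tilde I^L)=n(dL-\delta-dN).
\]
By Hensel's lemma, over each lift the fiber contains a family of jets of dimension $\sum e(\gamma_\xi)$. Subtract these dimensions and use \eqref{eq:jac}.
\end{proof}

\begin{prop}\label{prop:key}
Let $\zeta\in\overline\cG_d$ be a closed point over $0\in T$. Then for some $d'$ there is a closed point $\zeta'\in\overline\cG_{d'}$ over $0$ whose divisor is supported on $\sH_0$, whose degrees $\deg_{D_l,\Gamma}$ agree modulo $\Z$ with those of $\zeta$, and whose arcs satisfy
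\[
\textstyle\sum_\xi a(\gamma_\xi)\le n\delta+c .
\]
\end{prop}

\begin{proof}
Among all points with the given degrees modulo $\Z$, we may assume that $\zeta$ has minimal $d$. By Lemma \ref{lem:dim}(i) and Krull's theorem, $\zeta$ lies on an irreducible closed set $W\subset\overline\cG_d\cap\{\tau=0\}$ with $\dim W\ge ndN-\deg_R-c$. All degrees are constant on $W$ by Lemma \ref{lem:constant}.

We claim that $\sD$ is supported on $\sH_0$ at every closed point of $W$. Suppose that at some point it contains $\xi\notin\sH_0$. Choose a $\Bbbk[[s]]$-point of $\overline\cG_d$ through this point whose generic point is good, and choose a solution. Completing at $\xi$ gives a morphism $\Spec\Bbbk[[s,t]]\to X$ which sends the punctured spectrum to $X^\circ$. The pullback of $D_l$ is therefore an integral divisor, hence Cartier, so $\ord_{\gamma_\xi}D_l\in\Z$. Now discard the connected component of the relative divisor $\sD$ through $\xi$. The generic point stays good, the degrees are unchanged modulo $\Z$, and $d$ drops. This contradicts minimality.

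Only finitely many systems of contact vectors occur on $W$, so one of them occurs on a dense subset. Lemma \ref{lem:dim}(ii) shows that any point of this subset will do.
\end{proof}

The proofs in this subsection do not use the characteristic. They remain valid for a general reduction of all the data to positive characteristic.

\subsection{Smoothing arcs}

We call an arc $\Spec\Omega[[\lambda]]\to X$ \emph{smoothable} if it extends to a morphism $\Spec\Omega[[\lambda,\epsilon]]\to X$ which sends the punctured spectrum to $X^\circ$.

\begin{rem}\label{rem:smoothable}
Suppose that an $\Omega$-point of $\cM_d$ with $\tau\neq0$ satisfies the definition of a good point, except that its arc at one point outside $\sH$ is only known to be smoothable. Then it lies in $\overline\cG_d$. Indeed, deform this arc and keep the others constant. By Weierstrass preparation this defines an $\Omega[[\epsilon]]$-point of $\cM_d$, and its generic point is good.
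\end{rem}

\begin{prop}\label{prop:smoothing}
Let $\gamma\colon(T,0)\to X$ be a morphism from a smooth curve whose image meets $U$, and let $\lambda$ be a local parameter at $0$. Then $\gamma(\lambda^k)$ is smoothable for some $k\ge2$.
\end{prop}

\begin{proof}
It suffices to find $k\ge1$, since any multiple then works too. Shrink $T$ so that $\lambda$ is regular and vanishes only at $0$, and so that $\gamma(T\setminus0)\subset U$.

\medskip

\textbf{Step 1}: For a general vector $\mathbf b\in\Bbbk^n$ put
\[
\cC:=\{(\tau,z,x)\in T\times\A^1\times X\mid \pi(x)=\pi\gamma(\tau)+z\mathbf b\}.
\]
This scheme is finite and flat over $T\times\A^1$. Every component of $\cC_0$ meets $U$, so $\cC_0$ is reduced. For $\tau\ne0$, the morphism $\pi$ is \'etale over $\pi\gamma(\tau)$. By Bertini's theorem we may therefore shrink $T$ so that $\cC_\tau$ is smooth and lies in $X^\circ$ for all $\tau\neq0$. Let $\eta$ be a monic polynomial in $z$ which vanishes at $0$ and at the singular points of $\cC_0$. Let $\sP(\tau):=(\tau,0,\gamma(\tau))$.

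Since $X$ is klt, every $a(E_j,X)$ is positive. Hence there is a bound $d_0$ for the degree of $\sD$ at all points over $0$ where $\sD$ is supported on $\sH_0$ and $\sum a(\gamma_\xi)\le n\delta+n$.

Take the scheme $\cG_d$ of Lemma \ref{lem:dim}, with neither (a) nor (b) imposed. Let $\cG_d'\subset\cG_d\times(T\setminus0)$ be defined by $f(\sP(\tau))=\gamma(\sigma)$, where $\sigma$ is the second coordinate. Let $V_d$ be the scheme-theoretic image of $\cG_d'$ in $\cM_d\times T$.

\medskip

\textbf{Step 2}: We show that some $V_d$ with $d\le d_0$ has a point with $\sigma=0$ and $\tau\neq0$. If not, the Nullstellensatz gives an $m$ such that
\begin{equation}\label{eq:null}
\lambda(\tau)^m\in\lambda(\sigma)\cdot\cO_{V_d}\quad\text{for all } d\le d_0 .
\end{equation}
Spread out all data, including the morphisms $\cG_d'\to V_d$ for $d\le d_0$ and \eqref{eq:null}, over a finitely generated $\Z$-algebra. Reduce at a general closed point. We obtain the same situation over $\overline{\mathbb F}_q$, defined over $\mathbb F_q$, and we may take $q>m$.

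Compose $\cC\to X$ with the $q$-power Frobenius $\Fr\colon X\to X$ and complete along $\sH_0$. This gives a point of some $\cM_d$ with values in $\widehat\cO_{T,0}$. Its generic point is good for requirement (b) with $\Sigma=\{(\tau,\gamma(\Fr\tau))\}$, which has cost $n$. By Proposition \ref{prop:key}, there is a $d'\le d_0$ such that $\overline\cG_{d'}$ has a point over $0$.

Choose an $\overline{\mathbb F}_q[[s]]$-point through it whose generic point is good. Together with $\sigma:=\Fr\tau$, it defines a point of $V_{d'}$ with
\[
\ord_s\lambda(\sigma)=q\ord_s\lambda(\tau),\qquad 0<\ord_s\lambda(\tau)<\infty.
\]
This contradicts \eqref{eq:null}.

\medskip

\textbf{Step 3}: Return to $\Bbbk$. Choose a $\Bbbk[[s]]$-point of $V_d$ through the point found in Step 2, with generic point in the image of $\cG_d'$. The family $\cC$ is smooth over it. Completing a solution at $\sP$ gives a morphism $\Phi\colon\Spec\Bbbk[[s,\epsilon]]\to X$ which sends the punctured spectrum to $X^\circ$ and satisfies $\Phi(s,0)=\gamma(\sigma(s))$. The series $\lambda(\sigma(s))$ is non-zero and has no constant term, so it equals $s^k$ after a change of parameter.
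\end{proof}

\subsection{Valuations of small log discrepancy}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
Shrink $X$ around a point of the center of $v$ so that Subsection \ref{ss:model} applies, with $v$ a multiple of some $\ord_{E_j}$. Choose an algebraic arc $\gamma$ with the corresponding contact vector, and take $k$ from Proposition \ref{prop:smoothing}. Consider
\[
\cC:=\{uw=\tau^k\}\to\A^1_\tau,\qquad \eta:=u+w,\qquad
\phi:=\frac{(u+\tau)^k}{u}=u^{k-1}+\dots+k\tau^{k-1}+w .
\]
Here $\delta=1$, and we impose neither (a) nor (b).

The map $\gamma(\phi)$, defined on the completion of $\cC$ at the origin, gives a $\C[[\tau]]$-point of some $\cM_d$. On the generic fiber, the only arc which may start outside $U$ is the one at $u=-\tau$. This point is not on $\sH$, and the arc is $\gamma(\lambda^k)$ in a suitable coordinate. By Remark \ref{rem:smoothable}, the special point $\zeta$ lies in $\overline\cG_d$.

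On the branch $u=0$ of $\cC_0$ we have $\phi=w$, so the $D_l$-degree of $\zeta$ on this branch is $v(D_l)$. The total $D_l$-degree is an integer, because it is an integer at good points. Proposition \ref{prop:key} now gives arcs $\gamma_\pm$ at the two branches of the node with
\[
\ord_{\gamma_\pm}D_l\equiv\pm v(D_l)\pmod\Z,\qquad a(\gamma_+)+a(\gamma_-)\le n .
\]
Their contact vectors are non-zero. Take for $v_\pm$ the associated monomial valuations.
\end{proof}

The next statement is the form of lower semicontinuity that we need, cf.\ \cite{Lan26}.

\begin{prop}\label{prop:lsc}
Let $(X,B+M)$ be a $\Q$-factorial klt g-pair. Let $v$ be a valuation, possibly trivial, with center $V$. Let $V'\subsetneq V$ be a subvariety of codimension $c_0$ in $V$. Then some prime divisor $E'$ with center contained in $V'$ satisfies
\[
a(E',X,B+M)\le a(v,X,B+M)+c_0 .
\]
\end{prop}

\begin{proof}
We may assume that $v=\ord_E$ or that $v$ is trivial. Shrink $X$ so that Subsection \ref{ss:model} applies and $V'=V\cap\{g_1=\dots=g_{c_0}=0\}$ as sets. Choose $Y$ so that the nef part descends to it, and so that $E$, $\mu^{-1}(V')$ and the preimage of the support of $B$ are unions of divisors $E_j$.

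Suppose that $v=\ord_E$. Pick a point of $E$ over $V'$, and \'etale coordinates $z_1,\dots,z_n$ there with $E=\{z_1=0\}$ and $\bigcup E_j\subset\{z_1\cdots z_n=0\}$. Let $\Omega$ be an algebraic closure of $\C((\tau))$. Apply Proposition \ref{prop:smoothing} over $\Omega$ to the algebraic arc $(-\tau,\lambda,\dots,\lambda)$. It shows that $(-\tau,\lambda^k,\dots,\lambda^k)$ is smoothable for some $k$. Applying the $\C$-algebra automorphism $\exp(-\lambda\,\partial_\tau)$ of $\Omega[[\lambda,\epsilon]]$, we see that $(\lambda-\tau,\lambda^k,\dots,\lambda^k)$ is smoothable as well.

Take $\cC:=T\times\A^1_t$ and $\eta:=t$, where $T$ is an \'etale neighborhood of $0\in\A^1_\tau$. Consider the formal map
\[
f(\tau,t):=\big(t,(t+\tau)^k,\dots,(t+\tau)^k\big).
\]
For suitable $T$, the curve $f(\tau,0)$ is a morphism $T\to Y$. Impose (a) with the divisor $E$, and (b) with the equations $g_l(x)=g_l(f(\tau,0))$. The arc at $t=-\tau$ is smoothable, so the special point of $f$ lies in $\overline\cG_d$ by Remark \ref{rem:smoothable}. If $v$ is trivial, pick any point of $Y$ over $V'$, treat $z_1$ like the other coordinates, and omit (a).

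Since $\delta=0$, Proposition \ref{prop:key} gives an arc $\gamma'$ with $a(\gamma')\le a(v,X)+c_0$. It is a limit of the arcs at $\sP$ of good points. So it starts in $V'$, and its monomial valuation $v'$ is non-trivial and centered in $V'$. Semicontinuity of vanishing orders gives $\ord_{\gamma'}\mathfrak a\ge v(\mathfrak a)$ for every ideal $\mathfrak a\subset\cO_X$.

Put $G:=\mu^*(B+M)-M_Y$, where $M_Y$ is the trace of the nef part on $Y$. It remains to see that $v'(G)\ge v(G)$. The divisor $\mu^*B$ is a non-negative combination of divisors of ideals from $X$. The divisor $\mu^*M-M_Y$ is exceptional and anti-nef over $X$. As $X$ is $\Q$-factorial, it is a limit of exceptional anti-ample $\Q$-divisors, and each of these is a positive multiple of the divisor of such an ideal. All these divisors are supported on $\bigcup E_j$, where $v'$ and $\ord_{\gamma'}$ agree. This proves the inequality. Take for $E'$ the divisor of $v'$.
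\end{proof}

\section{Termination of Flips in Dimension 5}\label{sec:five}

We first give Shokurov's criterion \cite{Sho04}, in a form that also serves Section \ref{sec:main}. We then bound a difficulty, deduce that Cartier indices are bounded on terminalizations, and verify the criterion.

\begin{prop}\label{prop:shokurov}
Let $X_0\dto X_1\dto\cdots$ be a sequence of flips over $Z$ of $\Q$-factorial klt g-pairs, such that each $L_i$ lies over finitely many points of $Z$. Let $\alpha_i$ be the least value of $a_i$ on divisors centered in $L_i$. Then $\alpha_i\le\dim X_0$. If the $\alpha_i$ take only finitely many values, then the sequence is finite.

The same holds if the $X_i$ are only proper over $Z$, and each step is Zariski-locally on $Z$ an isomorphism or the restriction of such a flip, with $L_i\neq\emptyset$.
\end{prop}

\begin{proof}
The bound on $\alpha_i$ is Proposition \ref{prop:lsc} for the trivial valuation.

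Suppose that the sequence is infinite. After truncating it, there is an $\alpha$ such that $\alpha_i\ge\alpha$ for all $i$, with equality infinitely often. Every divisor centered in $L_i^+$ then has $a_{i+1}>\alpha$. A divisor computing $\alpha_i=\alpha$ was thus unaffected by the earlier flips. Let $W_i$ be its center on $X_0$. The $W_i$ are distinct, and infinitely many have the same dimension $e$. Hence there is a subvariety $V\subset X_0$ with $c_0:=\dim V-e>0$ in which some of these $W_i$ are dense.

Take a log resolution on which the preimage of $V$ is a union of divisors $E_j$, unless $V=X_0$. Over a dense open subset of $V$, all strata lying over $V$ are smooth. Apply \eqref{eq:split} to a divisor whose center $W_i$ meets this open set. We get a valuation $v$, possibly trivial, with center $V$ and $a_0(v)\le\alpha-c_0$. It is never affected by a flip, so the strict transforms $V_i\subset X_i$ of $V$ are defined. Proposition \ref{prop:lsc} gives
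\[
\dim(V_i\cap L_i)\le e,\qquad \dim(V_{i+1}\cap L_i^+)<e,
\]
and the first inequality is an equality infinitely often.

Let $A_i\subset H_{2e}(V_i,\Q)$ be spanned by the $e$-dimensional subvarieties lying in fibers over $Z$. Collapsing the compact sets $V_i\cap L_i$ and $V_{i+1}\cap L_i^+$ gives homeomorphic spaces. So we have maps
\[
A_i\longrightarrow H_{2e}(V_i,V_i\cap L_i;\Q)\cong H_{2e}(V_{i+1},V_{i+1}\cap L_i^+;\Q)\longleftarrow A_{i+1}.
\]
They have the same image, and the one on the right is injective for dimension reasons. An $e$-dimensional component of $V_i\cap L_i$ lies in the kernel of the one on the left. Its class is non-zero, because it has positive degree with respect to a divisor that is ample near its fiber. Thus $\dim A_i$ never increases and drops infinitely often, which is absurd.
\end{proof}

For the rest of this section, $Z$ is a point and $(X_i,B_i+M)$ is an infinite sequence of flips of $\Q$-factorial NQC klt g-pairs of dimension $n$.

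Apart from the prime divisors on $X_0$, only finitely many valuations have $a_0\le1$, by \eqref{eq:split}. After truncating the sequence, the set $\{v\mid a_i(v)\le1\}$ is therefore independent of $i$. Choose $0<\varepsilon<\frac12$ such that $a_0$ takes no value in $(0,\varepsilon)\cup(1,1+\varepsilon)$. Then the same holds for every $a_i$.

By a \emph{model} we mean any $\Q$-factorial terminalization $(Y,\Delta_i+M)$ of any $(X_i,B_i+M)$, see \cite[Lemma 2.12]{CT}. It extracts exactly the exceptional divisors with $a_i\le1$. All models are thus isomorphic in codimension one, and we identify their prime divisors. Each model is terminal, hence smooth in codimension two. We call a prime divisor $E$ over $Y$ \emph{twisted} if $\ord_ED\notin\Z$ for some Weil divisor $D$ on $Y$. Put
\[
\cV(Y):=\{E\text{ exceptional over }Y\mid a_i(E)<2+\varepsilon\}.
\]

\begin{prop}\label{prop:count}
The number of twisted divisors in $\cV(Y)$ is bounded independently of the model $Y$.
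\end{prop}

\begin{proof}
\textbf{Step 1}: We define the difficulty. For a prime divisor $S\subset Y$ put $\kappa_S:=\lfloor1/a_i(S)\rfloor$. This does not depend on $i$, and it equals $1$ unless $S$ has coefficient at least $\frac12$ in $\Delta_i$.

Let $W\subset Y$ be a subvariety of codimension two. Terminality gives $\mult_W\Delta_i<1$. So $W$ lies on at most one $S$ with $\kappa_S\ge2$, and this $S$ is smooth at the generic point of $W$. Put $\kappa_W:=\kappa_S$ in that case, and $\kappa_W:=1$ otherwise. Let $\nu_W$ be the number of elements of $\cV(Y)$ with center $W$. The blow-up of $W$, and the weighted blow-ups with weights $(l,1)$, where $S$ has weight $l\le\kappa_S$, show that $\nu_W\ge\kappa_W$. Let $\nu'$ be the number of elements of $\cV(Y)$ whose center has codimension at least three.

Apply \eqref{eq:split} to $E\in\cV(Y)$ on a log resolution of $Y$.
\begin{itemize}
\item Only finitely many $E$ have $\ell=0$.
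\item If $\ell\ge2$, then $\ell=2$ and $\mm=0$. So $E$ is the blow-up of a codimension two subvariety which lies on no $E_j$.
\item If $\ell=1$, then $\mm\neq0$ and $a_i(v_\mm)\le1$. So $v_\mm=l\ord_S$, where $S\subset Y$ and $l\le\kappa_S$. Then $E$ is the $(l,1)$-weighted blow-up of a divisor in $S$ which lies on no other $E_j$.
\end{itemize}
Consequently $\nu'$ and all $\nu_W$ are finite, and $\nu_W=\kappa_W$ for all but finitely many $W$.

Let $\beta(\cdot)$ be the coefficient of degree $2n-4$ in the virtual Poincar\'e polynomial. It is additive over locally closed decompositions. On sets of dimension at most $n-2$ it counts the components of dimension $n-2$. Define
\[
\dif(Y):=\beta(Y)+\sum_S(\kappa_S-1)\beta(S)+\sum_W(\nu_W-\kappa_W)+\nu' .
\]

\medskip

\textbf{Step 2}: Let $Y_0$ be a model of $X_0$. We show that $\dif(Y)\le\dif(Y_0)$. Choose a common smooth open subset $Y^\circ$ whose complements have codimension at least two and contain all $W$ with $\nu_W\ne\kappa_W$. By additivity,
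\[
\dif(Y)=\beta(Y^\circ)+\sum_S(\kappa_S-1)\beta(S\cap Y^\circ)+\#\{E\in\cV(Y)\text{ centered in }Y\setminus Y^\circ\},
\]
provided that we also remove the finitely many centers counted by $\nu'$ on both models. The same formula holds for $Y_0$. Since $\cV(Y)\subset\cV(Y_0)$, the inequality follows.

\medskip

\textbf{Step 3}: If $\kappa_S\ge2$, then $\beta(S)\ge0$. Indeed, $S$ is regular in codimension one. For a resolution $\tilde S\to S$ which is an isomorphism over the smooth locus, $\beta(S)$ is $b_2(\tilde S)$ minus the number of exceptional divisors. These divisors are linearly independent in cohomology.

It now suffices to find at least $-\beta(Y)$ untwisted elements of $\cV(Y)$ with centers of codimension three. Twisted divisors are centered in the singular locus, so their number in $\cV(Y)$ is then at most $\beta(Y)+\nu'\le\dif(Y_0)$.

\medskip

\textbf{Step 4}: We use the intersection complex of $Y$ and its weights \cite{BBD,Sai90}, normalized so that $\mathcal H^0=\Q$. Stratify $Y$ so that its cohomology sheaves $\mathcal H^j$ are local systems on the strata. For $j>0$ they vanish on the smooth locus. On a stratum $Q$ of codimension $c\ge3$, they vanish for $j\ge c$ and have weights at most $j$.

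Thus $H^p_c(Q,\mathcal H^j)$ has weights at most $p+j\le2n-c-1$. For $j>0$, weight $2n-4$ can occur only when $c=3$, $j=2$ and $p=2n-6$. In that case the dimension of the group is the dimension $\sigma_Q$ of the monodromy coinvariants of $\mathcal H^2|_Q$. Intersection cohomology of a projective variety is pure, so taking Euler characteristics in weight $2n-4$ gives
\[
0\le\dim IH^{2n-4}(Y)\le\beta(Y)+\sum_{\operatorname{codim}Q=3}\sigma_Q .
\]

Let $\xi$ be the generic point of such a $Q$. The strict henselization $\cO^{sh}_{Y,\xi}$ is an isolated rational singularity of dimension three, and the stalk of $\mathcal H^2$ is the second cohomology of its punctured spectrum. The first Chern class identifies this cohomology with the class group, up to torsion; see \cite[Satz 6.1]{Fle81}, and \cite{Elk73} for the passage to the henselization. With $\Q_\ell$-coefficients the identification is Galois equivariant. The Galois action on the class group factors through a finite group. Hence $\sigma_Q$ is the rank of $\Cl(\cO^h_{Y,\xi})$.

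Choose an \'etale neighborhood $Y'\to Y$ of $\xi$, with trivial residue field extension, on which these classes are defined. Let $Y''\to Y'$ be a small $\Q$-factorialization \cite{BCHM}. By the base point free theorem, a divisor which is numerically trivial on the fiber over $\xi$ is $\Q$-Cartier on $Y'$ at $\xi$. So this fiber contains at least $\sigma_Q$ curves.

The generic point of each such curve is a smooth point of codimension two on the terminal variety $Y''$. Blowing it up gives an untwisted divisor $E$ with center $\xi$ and $a(E,Y)=2$. These divisors remain distinct over $Y$, since $Y$ and $Y'$ have the same completion at $\xi$. This provides the divisors required in Step 3.
\end{proof}

\begin{prop}\label{prop:index}
If $n\le5$, then there is a positive integer $I$ such that $ID$ is Cartier for every Weil divisor $D$ on every model $Y$.
\end{prop}

\begin{proof}
Let $b$ be the bound of Proposition \ref{prop:count}. Suppose that a valuation $v=m\ord_E$ is non-integral on some Weil divisor and has $a(v,Y)<2+\varepsilon$. Then $E$ is exceptional, so $a(E,Y)\ge a_i(E)\ge1+\varepsilon$. Hence $m=1$, and $E$ is a twisted element of $\cV(Y)$. There are thus at most $b$ such valuations.

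Suppose that some $a(E,Y)$ has denominator $r$. For each integer $0<j<\varepsilon r$, some multiple of $\ord_E$ has log discrepancy congruent to $j/r$ modulo $\Z$. Theorem \ref{thm:rec}, applied to $K_Y$, gives $v_\pm$ with
\[
a(v_\pm,Y)\equiv\pm j/r\pmod\Z,\qquad a(v_+,Y)+a(v_-,Y)\le5 .
\]
Either $a(v_+,Y)\le2+j/r<2+\varepsilon$, or $a(v_+,Y)>3$ and then $a(v_-,Y)<2$. Different $j$ give different valuations, so $\varepsilon r\le b+1$. Hence all $a(E,Y)$ lie in $\frac1{r_0}\Z$, with $r_0$ independent of $Y$.

Next, suppose that $r_0\ord_ED$ has denominator $r$. Apply Theorem \ref{thm:rec} to $K_Y$, $D$ and $jr_0\ord_E$, for $0<j\le r/2$. Both $a(v_\pm,Y)$ are integers, so one of them is at most $2$. The values on $D$ distinguish different $j$, so $\lfloor r/2\rfloor\le b$.

Thus there is a uniform $I$ such that $ID$ pulls back to a Cartier divisor on a resolution of $Y$. An MMP of this resolution over $Y$ ends with $Y$, and Cartier divisors which are trivial on its steps remain Cartier \cite[Theorem 3.25]{KM98}.
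\end{proof}

\begin{lem}\label{lem:coeff}
If $n\le5$, then $\Delta_i$ is independent of $i$ for $i\gg0$.
\end{lem}

\begin{proof}
The $\Delta_i$ decrease to a limit $\Delta_\infty\ge0$. Suppose that $F_i:=\Delta_i-\Delta_\infty\ne0$ for all $i$.

The divisor $F_i$ is effective and exceptional over $X_i$. For small $t>0$, run a $(K_Y+\Delta_i+tF_i+M)$-MMP over $X_i$ with ample scaling. It terminates \cite[Lemma 4.4]{BZ16} and contracts $F_i$. Just before its first divisorial contraction, we have a model $Y$ and an extremal ray which is $F_i$-negative, is $(K_Y+\Delta_i+M)$-trivial, and sweeps out a component $S$ of $F_i$.

Through a general point of $S$ there is a curve $\Gamma$ in this ray with $(K_Y+S)\cdot\Gamma\ge-2n$. Indeed, we may assume that $K_Y+S$ is negative on the ray. On a general fiber of the normalization of $S$ it restricts to the canonical class plus an effective divisor, so \cite[Theorem 5]{MM86} applies.

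The curve $\Gamma$ has non-negative degree on the other prime divisors, and on the traces $M_j$ of the $M_j'$. For $\Delta\in\{\Delta_i,\Delta_\infty\}$, with coefficients $b_{S'}$, we have
\[
(K_Y+\Delta+M)\cdot\Gamma=(K_Y+S)\cdot\Gamma+(1-b_S)(-S\cdot\Gamma)+\sum_{S'\ne S}b_{S'}S'\cdot\Gamma+\sum_j\mu_jM_j\cdot\Gamma .
\]
For $\Delta=\Delta_i$ the left side is $0$, so $-S\cdot\Gamma\le2n/\varepsilon$. For $\Delta=\Delta_\infty$ the left side is $-F_i\cdot\Gamma$, and
\[
0<-F_i\cdot\Gamma\le\frac{2n}\varepsilon\mult_SF_i\longrightarrow0\qquad(i\to\infty).
\]
However, by Proposition \ref{prop:index}, the right side then lies in a fixed set with no accumulation point. This is a contradiction.
\end{proof}

\begin{thm}\label{thm:klt}
Flips terminate for projective $\Q$-factorial NQC klt g-pairs of dimension at most $5$.
\end{thm}

\begin{proof}
Take an infinite sequence as above. By Lemma \ref{lem:coeff}, the coefficients of the $\Delta_i$ lie in a finite set. Decompose the models as in Theorem \ref{thm:uniform}(ii). By Proposition \ref{prop:index}, the log discrepancies of the summands are non-negative rational numbers with bounded denominators. So the functions $a_i$ together take only finitely many values in $[0,n]$. This contradicts Proposition \ref{prop:shokurov}.
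\end{proof}

\begin{rem}\label{rem:limit}
The dimension was used only in Proposition \ref{prop:index}, and its proof does not extend to $n=6$. For odd $r$, the singularity $\frac1r(1,1,1,-1,-1,-2)$ has index $r$, but every divisor centered at the origin has log discrepancy greater than $\frac52$.
\end{rem}

\section{Proofs of the Main Results}\label{sec:main}

We begin with a variant of Birkar's threshold argument \cite{Bir07}, cf.\ \cite[Theorem 4.1]{CT}, in which the auxiliary divisor is trivial on the flips.

\begin{lem}\label{lem:trivial}
Assume $(\mathrm T_{n-1})$. Consider a sequence of flips of a $\Q$-factorial NQC klt g-pair $(X/Z,B+M)$ of dimension $n$. Let $G\ge0$ be a Weil divisor whose strict transforms $G_i$ are numerically trivial on all flipping rays. Then only finitely many $L_i$ meet $G_i$.
\end{lem}

\begin{proof}
Suppose not, and let $t_1$ be the lc threshold of $G$. The flips are also flips for $(X,(B+t_1G)+M)$. Lift them by Theorem \ref{thm:quoted}(i) to an MMP on a dlt blow-up $(Y,\Delta+M)$. The pullback $G_Y$ of $G$ is trivial on every step.

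If $L_i$ meets $G_i$, then $G_i$ contains a flipping curve, so some lifted step is not an isomorphism near $G_Y$. Hence infinitely many lifted steps meet $G_Y$. After truncation, Theorem \ref{thm:quoted}(ii) lets us assume that all steps are flips disjoint from $\lfloor\Delta\rfloor$.

Let $B'$ and $G'$ be obtained from the strict transforms of $B$ and $G$ by deleting the components of $\lfloor\Delta\rfloor$. Then $\Delta-\lfloor\Delta\rfloor=B'+t_1G'$, and $G_Y-G'$ is supported on $\lfloor\Delta\rfloor$. So the lifted steps are $G'$-trivial flips of $(Y,B'+M)$, and infinitely many of them meet $G'$. As $(Y,(B'+t_1G')+M)$ is klt, the lc threshold $t_2$ of $G'$ with respect to $(Y,B'+M)$ exceeds $t_1$.

Repeating the construction gives thresholds $t_1<t_2<\cdots$, contrary to Theorem \ref{thm:uniform}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:base}]
By Remark \ref{rem:lctoklt} we may assume that the g-pair is $\Q$-factorial klt. Suppose that there is an infinite sequence of flips.

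\medskip

\textbf{Step 1}: Let $S$ be the pullback of a very general hyperplane section of $Z$. Then $(X,(B+S)+M)$ is dlt and has the same flips. The strict transform of $S$ meets every $L_i$ whose image in $Z$ has positive dimension. By Theorem \ref{thm:quoted}(ii) we may truncate the sequence so that every $L_i$ lies over finitely many points.

\medskip

\textbf{Step 2}: Only finitely many points of $Z$ occur altogether. Otherwise choose distinct such points $z_1,z_2,\dots$. For each $j$, consider the first flip whose locus meets the fiber over $z_j$. Over a small neighborhood of $z_j$ its source is $X_0$, and it changes only that fiber.

Perform these local modifications of $X_0$ one after another, gluing over $Z$. We get an infinite sequence as in the last part of Proposition \ref{prop:shokurov}. Its numbers $\alpha_j\le n$ are log discrepancies of the single g-pair $(X_0,B_0+M)$, so they take finitely many values. This contradicts that proposition.

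\medskip

\textbf{Step 3}: Since $\dim Z>0$, some effective Cartier divisor on $Z$ contains all these points. Its pullback is trivial on every flip and contains every $L_i$. This contradicts Lemma \ref{lem:trivial}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:five}]
There are no flips in dimension at most $2$. Let $n\le5$ and assume $(\mathrm T_{n-1})$. Then $(\mathrm T_n)$ follows from Theorem \ref{thm:klt} if $Z$ is a point, and from Theorem \ref{thm:base} otherwise. Remark \ref{rem:lctoklt} gives the lc case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:six}]
Theorem \ref{thm:five} gives $(\mathrm T_5)$, so Theorem \ref{thm:base} settles the case $\dim Z>0$. In particular, smooth sixfolds with relatively pseudo-effective canonical class have minimal models over bases of positive dimension.

By \cite{OAIc}, every projective lc $\Q$-pair with pseudo-effective log canonical divisor has a minimal model. So the same holds over a point. Theorem \ref{thm:quoted}(iv) now provides an NQC weak Zariski decomposition whenever $K_X+B+M$ is pseudo-effective, and Theorem \ref{thm:quoted}(iii) completes the proof.
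\end{proof}

\end{document}
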